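# The Conca–Herzog conjecture and descent polynomials of two-dimensional posets, via an exceptional Riemann–Roch formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Conca and Herzog that every ladder determinantal ring has a log-concave $h$-vector. More generally, we prove log-concavity for every Kazhdan–Lusztig variety at a 321-avoiding permutation. The same method proves the log-concavity form of Neggers' conjecture for all posets of order dimension at most two, and log-concavity of the $h^*$-polynomial of every unit flow polytope. The method is a Möbius deformation of the exceptional Riemann–Roch formula of Berget, Eur, Spink and Tseng.

## 1. Introduction

We call a sequence *log-concave* if it is nonnegative, has no internal zeros, and satisfies $h_k^2\ge h_{k-1}h_{k+1}$. Such a sequence is unimodal. The *$h$-vector* of a standard graded algebra $A$ is defined by
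$$\sum_{k\ge0}(\dim A_k)\,t^k=\frac{h(t)}{(1-t)^{\dim A}},\qquad h(t)=\sum_k h_kt^k .$$

### 1.1. Ladder determinantal rings

Let $\mathbf X$ be an $a\times b$ matrix of variables over a field $\Bbbk$. A *ladder* is a set $Y$ of entries with the following property: if $(i,j),(i',j')\in Y$ with $i\le i'$ and $j\le j'$, then the whole rectangle they span lies in $Y$. Fix
$$M=[\rho_1<\dots<\rho_r\mid\gamma_1<\dots<\gamma_r],\qquad 1\le\rho_k\le a,\quad 1\le\gamma_k\le b,$$
and put $\rho_{r+1}=a+1$ and $\gamma_{r+1}=b+1$. The ideal $I_M(Y)$ is generated, for $1\le k\le r+1$, by the $k\times k$ minors contained in $Y$ that lie in the last $\rho_k-1$ rows or in the last $\gamma_k-1$ columns. The *ladder determinantal ring* is $R_M(Y)=\Bbbk[Y]/I_M(Y)$.

Stanley's conjecture that graded Cohen–Macaulay domains have log-concave $h$-vectors is false in general. Conca and Herzog [CH] conjectured that it holds for ladder determinantal rings. We use the formulation in [Rub]. The best previous results known to us are these.

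- Rubey [Rub] proved the case $r=1$, that is, $2\times2$ minors. Alexandersson and Jal [AJ] proved ultra-log-concavity for the polynomials arising in that case.
- Constantinescu and Mateev [CM] treated maximal minors. For minors of one size in a full matrix, $h(t)$ is a specialized Schur polynomial [EH], so that case can be deduced from [HMMS].
- For matrix Schubert varieties, the theorem of Nguyen-Dang and Wang [NW] on Grothendieck polynomials gives the weaker statement that $h(1+t)$ has log-concave coefficients.

We prove the conjecture in full.

**Theorem A.** *For every field, every ladder $Y$ and every $M$, the $h$-vector of $R_M(Y)$ is log-concave.*

This follows from a more general result. Kazhdan–Lusztig varieties, the transverse slices of Schubert varieties, are recalled in §3.

**Theorem B.** *Let $N$ be a Kazhdan–Lusztig variety at a 321-avoiding permutation, over an algebraically closed field. There are a smooth irreducible projective variety $Z$ and globally generated vector bundles $\mathcal A,\mathcal B$ on $Z$ such that*
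$$h_k(N)=\int_Z c_k(\mathcal A)\,c_{\dim Z-k}(\mathcal B)\qquad\text{for all }k.$$
*In particular, the $h$-vector of $N$ is log-concave.*

Theorem B also covers all matrix Schubert varieties and all two-sided mixed ladder determinantal varieties. The inequalities are sharp, since a determinant hypersurface has $h$-vector $(1,\dots,1)$.

### 1.2. Posets and flows

Let $P$ be a naturally labelled poset with $n$ elements. Let $W_P(t)=\sum_k w_kt^k$ count its linear extensions by descents. Equivalently [Sta], if $\Omega_P(k+1)$ is the number of order-preserving maps $P\to\{0,\dots,k\}$, then
$$\sum_{k\ge0}\Omega_P(k+1)\,t^k=\frac{W_P(t)}{(1-t)^{n+1}}.\tag{1}$$

Neggers [Neg] conjectured that $W_P$ is real-rooted. Stembridge [Ste] disproved this with posets of width two. Log-concavity, conjectured by Brenti [Bre], and even unimodality remain open.

Unimodality is known for graded posets [RW]. Real-rootedness is known for several families, including Ferrers posets [Bre], series-parallel posets [Wag], zigzags [Tor] and crowns [CF]. Ultra-log-concavity is known for posets of width two [AJ].

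A poset has *dimension at most two* if it is an induced subposet of a product of two chains. This class contains the Ferrers, series-parallel, zigzag and width-two posets, and all planar lattices. Its polynomials $W_P$ are exactly the descent polynomials of lower intervals in the right weak order on permutations [BW].

**Theorem C.** *If $P$ has dimension at most two, then $\big(w_k/\binom nk\big)_k$ is log-concave. Hence $W_P$ is log-concave and unimodal.*

We do not settle the conjecture for posets of higher dimension or for arbitrary labellings.

It is unknown whether the $h^*$-polynomials of unit flow polytopes are real-rooted [BJ]. We obtain the following along the way.

**Theorem D.** *For every finite acyclic digraph with one source and one sink, the polytope of unit flows has a log-concave $h^*$-polynomial.*

### 1.3. The method

Berget, Eur, Spink and Tseng [BEST, §10] observed that the substitution $T_i=1+z_i$ turns the $K$-theoretic localization formula on the permutohedral variety into the cohomological one. The reason is that all tangent weights are ratios $T_i/T_j$. A Chern class of a tautological bundle then takes the place of the Todd class.

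We substitute $(1+z)/(1+tz)$ instead, where $t$ is the variable of the Hilbert series. Each tangent weight now contributes one factor $1-t$, and these factors remove the denominator of the Hilbert series. The Todd class becomes a product $c_t(\mathcal A)c(\mathcal B)$, whose integral is $h(t)$.

The grouping of factors on a Bott–Samelson tower into globally generated bundles, in §3.3, follows an idea used in [NW].

## 2. Two tools

Put $\mu(z)=(1+z)/(1+tz)$, so that $\mu(0)=1$ and $\mu(\infty)=1/t$. Direct calculation gives
$$1-\frac{\mu(z)}{\mu(z')}=\frac{(1-t)(z'-z)}{(1+tz)(1+z')},\qquad
1-t\mu(z)=\frac{1-t}{1+tz},\qquad
1-\frac1{t\mu(z)}=\frac{1-t}{-t(1+z)}.\tag{2}$$

We use the following results of Brändén and Huh [BH].

- The volume polynomial of nef divisors on an integral projective variety over an algebraically closed field is Lorentzian (Theorem 4.6).
- Taking the multi-affine part and identifying variables both preserve the Lorentzian property (Corollary 3.5 and Theorem 2.10).
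- A form $\sum a_kx^ky^{d-k}$ is Lorentzian if and only if $a_k/\binom dk$ is log-concave (Example 2.26).

**Lemma 1.** *Let $Z$ be an integral projective variety of dimension $d$.*

(a) *If $\mathcal A,\mathcal B$ are globally generated vector bundles, then $\int_Zc_k(\mathcal A)c_{d-k}(\mathcal B)$ is log-concave in $k$.*

(b) *If $D_i,D'_j$ are nef divisor classes and $\sum_k h_kt^k=\int_Z\prod_i(1+D_i)\prod_j(1+tD_j')$, then $h_k/\binom dk$ is log-concave.*

*Proof.* (a) We argue as in [BEST, §9]. Write $\mathcal A$ and $\mathcal B$ as quotients of trivial bundles, with kernels $\mathcal K,\mathcal K'$ of positive ranks $e+1,e'+1$. Consider the fibre product $\mathbb P(\mathcal K)\times_Z\mathbb P(\mathcal K')$ of their bundles of lines. It is integral, and its two hyperplane classes $\delta,\epsilon$ are nef. Since $c(\mathcal K)^{-1}=c(\mathcal A)$ and $c(\mathcal K')^{-1}=c(\mathcal B)$,
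$$\int\delta^{e+k}\epsilon^{e'+d-k}=\int_Zc_k(\mathcal A)c_{d-k}(\mathcal B).$$
The left side is log-concave by the first and third facts above.

(b) Take the multi-affine part of $\frac1{d!}\int_Z(\sum a_iD_i+\sum b_jD'_j)^d$. Setting all $a_i=y$ and all $b_j=x$ gives $\sum h_kx^ky^{d-k}$, which is therefore Lorentzian. ∎

## 3. Proof of Theorem B

Let $V=\Bbbk^n$ have basis $e_1,\dots,e_n$. Let $T$ be the diagonal torus, with characters $\tau_1,\dots,\tau_n$. Fix a permutation $v$, and write $x\prec y$ if $v(x)<v(y)$. An *inversion* is a pair $(x,y)$ with $x<y$ and $y\prec x$. Define two flags:

- $G_j$ is spanned by the first $j$ basis vectors in the order $<$;
- $F_i$ is spanned by the last $i$ basis vectors in the order $\prec$.

Let $B$ be the stabilizer of $F$. A Schubert variety is the closure of a $B$-orbit in the flag variety.

Let $U$ be the group of maps $e_x\mapsto e_x+\sum_{y>x}\xi_{yx}e_y$. Then $UG\cong U$ is an open neighbourhood of $G$. Put $U'=U\cap B$, and let $U''$ be the subgroup where $\xi_{yx}=0$ unless $(x,y)$ is an inversion. Multiplication $U'\times U''\to U$ is an isomorphism of varieties.

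The *Kazhdan–Lusztig varieties at $v$* are the varieties $N=X\cap U''G$, where $X$ is a Schubert variety containing $G$; see [WY, Rob]. Since $X$ is $U'$-stable, there is a $T$-equivariant isomorphism
$$X\cap UG\cong U'\times N.\tag{3}$$
In particular, $N$ is integral.

Assume now that $v$ avoids 321. Then no index is both the first member of an inversion and the second member of another. So there is a partition $\{1,\dots,n\}=C\sqcup R$ such that
$$\text{every inversion lies in }C\times R.\tag{4}$$
Write $V=V_C\oplus V_R$. Let $\lambda(t)\in T$ act by $t$ on $V_C$ and trivially on $V_R$. The coordinate $\xi_{yx}$ on $U''$ has weight $\tau_x/\tau_y$, which restricts to $t$ on $\lambda$. Thus $N$ is a cone in the affine space $U''$, and $\lambda$ induces the standard grading on $\Bbbk[N]$.

### 3.1. A resolution

Every permutation has a reduced word of the form
$$(s_{m_n}s_{m_n+1}\cdots s_{n-1})\,(s_{m_{n-1}}\cdots s_{n-2})\cdots,\qquad 1\le m_j\le j,$$
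where the factor indexed by $j$ is empty if $m_j=j$. Let $\pi:\widetilde X\to X$ be the Bott–Samelson resolution for such a word.

Explicitly, $\widetilde X$ parametrizes arrays of subspaces $(S^j_i)_{0\le i\le j\le n}$ with $\dim S^j_i=i$ and $S^n_i=F_i$, such that
$$S^{j-1}_i=S^j_i\quad(i<m_j),\qquad\quad S^{j-1}_{i-1}\subset S^{j-1}_i\subset S^j_{i+1}\quad(m_j\le i\le j-1).$$
It is a tower of $\mathbb P^1$-bundles, with one step for each condition of the second kind. The map $\pi$ sends an array to the flag $(S^j_j)_j$. It is $B$-equivariant and birational, and $R\pi_*\mathcal O_{\widetilde X}=\mathcal O_X$ in every characteristic [BK, Chapter 3].

Put $\widetilde N=\pi^{-1}(N)$. As in (3), we have $\pi^{-1}(UG)\cong U'\times\widetilde N$. Hence $\widetilde N$ is smooth, of dimension $\dim N$. Let $Z=\pi^{-1}(G)$, with its reduced structure.

### 3.2. The central fibre

**Lemma 2.** *For each $(i,j)$, either $S^j_i\subseteq V_C$ at every point of $Z$, or $S^j_i$ is a constant coordinate subspace on $Z$. Moreover, $Z$ is the $\lambda$-fixed locus of $\widetilde N$, and it is smooth, irreducible and projective.*

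*Proof.* We always have $S^{j-1}_i\subset S^j_{i+1}$. So on $Z$,
$$S^j_i\subseteq G_j\cap F_{i+n-j}.$$
Suppose the right side is not contained in $V_C$. Then it contains some $e_y$ with $y\in R$. If a basis vector $e_x$ lay in neither $G_j$ nor $F_{i+n-j}$, we would have $y<x$ and $x\prec y$. Then $(y,x)$ would be an inversion, contrary to (4). Hence $G_j+F_{i+n-j}=V$. The intersection therefore has dimension $i$ and equals $S^j_i$.

It follows that $\lambda$ fixes $Z$ pointwise. Conversely, $G$ is the only $\lambda$-fixed point of $N$. So $Z=\widetilde N^\lambda$, and the fixed locus of a torus on a smooth variety is smooth. Finally, $Z$ is projective, and it is connected because $\pi_*\mathcal O_{\widetilde X}=\mathcal O_X$. ∎

By Lemma 2, the quotients $\mathcal Q^j_i=V_C/(S^j_i\cap V_C)$ are globally generated $T$-equivariant vector bundles on $Z$. Define
$$\mathcal A=\bigoplus_{j=1}^n\mathcal Q^j_{m_j-1},\qquad \mathcal B=\bigoplus_{j=1}^n\mathcal Q^j_{m_j}.$$

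### 3.3. Tangent weights

Let $p\in Z^T$. This is one of finitely many arrays of coordinate subspaces. As a representation of $T$,
$$T_p\widetilde X\cong\bigoplus_{j}\ \bigoplus_{i=m_j}^{j-1}\operatorname{Hom}\big(S^{j-1}_i/S^{j-1}_{i-1},\ S^j_{i+1}/S^{j-1}_i\big).\tag{5}$$
Also $T_p\widetilde X\cong\operatorname{Lie}U'\oplus T_p\widetilde N$. So the weights of $T_p\widetilde N$ are $\tau_y/\tau_x$, where $(x,y)$ runs over a multiset $\Phi_p$ of pairs with $x\ne y$.

The $\lambda$-fixed part of $T_p\widetilde N$ is $T_pZ$. By Lemma 2, rescaling the vectors $e_y$ with $y\in R$ acts trivially on $Z$. Therefore:

1. $\Phi_p$ contains no pair in $R\times R$.
2. Its pairs in $C\times C$ give exactly the weights of $T_pZ$.
3. The number $\nu$ of its pairs in $R\times C$ is independent of $p$. Indeed, $\nu$ is the rank of a $\lambda$-eigenbundle of $T\widetilde N|_Z$, and $Z$ is connected.

Next we add up the source lines and the target lines of (5) in the representation ring. Put $\Sigma_j=\sum_{i\le j}[S^j_i]$. Since $S^{j-1}_i=S^j_i$ for $i<m_j$, we have
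$$\sum_{i=m_j}^{j-1}[S^{j-1}_i/S^{j-1}_{i-1}]=[G_{j-1}]-[S^j_{m_j-1}],$$
$$\sum_{i=m_j}^{j-1}[S^j_{i+1}/S^{j-1}_i]=\Sigma_j-\Sigma_{j-1}-[S^j_{m_j}].$$
Now sum over $j$. The classes $[G_{j-1}]$, the class $\Sigma_n=\sum_i[F_i]$, and the pairs coming from $\operatorname{Lie}U'$ do not depend on $p$. Thus, modulo terms independent of $p$,
$$\sum_{(x,y)\in\Phi_p}\tau_x\equiv-\sum_j[S^j_{m_j-1}],\qquad
\sum_{(x,y)\in\Phi_p}\tau_y\equiv-\sum_j[S^j_{m_j}].$$
Keep only the characters indexed by $C$. The right sides become $[\mathcal A_p]$ and $[\mathcal B_p]$, again modulo terms independent of $p$.

Write $z_x=c_1^T(\tau_x)$ and $c^T_t=\sum_kt^kc^T_k$. We have shown that
$$\prod_{\substack{(x,y)\in\Phi_p\\x\in C}}(1+tz_x)\prod_{\substack{(x,y)\in\Phi_p\\y\in C}}(1+z_y)=\kappa\cdot c^T_t(\mathcal A)|_p\;c^T(\mathcal B)|_p,\tag{6}$$
where $\kappa$ is a Laurent monomial in the $1+z_x$ and $1+tz_x$ that is independent of $p$.

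### 3.4. From $K$-theory to Chow theory

Let $H_N(\tau)$ be the $T$-graded Hilbert series of $\Bbbk[N]$. Since $R\pi_*\mathcal O_{\widetilde X}=\mathcal O_X$, localization in equivariant $K$-theory [Tho] expresses the Hilbert series of $X\cap UG$ as a sum over the fixed points above $G$. Cancelling the factor that comes from $U'$ gives
$$H_N(\tau)=\sum_{p\in Z^T}\ \prod_{(x,y)\in\Phi_p}\frac1{1-\tau_x/\tau_y}.$$

Substitute $\tau_x=\mu(z_x)$ for $x\in C$ and $\tau_y=1/t$ for $y\in R$. No denominator vanishes, by property 1 above. By (2),
$$\frac{1-t}{1-\tau_x/\tau_y}=
\begin{cases}
(1+tz_x)(1+z_y)/(z_y-z_x),&(x,y)\in C\times C,\\
1+tz_x,&(x,y)\in C\times R,\\
-t(1+z_y),&(x,y)\in R\times C.
\end{cases}$$
We have $|\Phi_p|=\dim N$. Properties 2 and 3, together with (6), now give
$$(1-t)^{\dim N}H_N=(-t)^\nu\kappa\sum_{p\in Z^T}\frac{c^T_t(\mathcal A)|_p\,c^T(\mathcal B)|_p}{c^T_{\rm top}(T_pZ)}=(-t)^\nu\kappa\int_Z^Tc^T_t(\mathcal A)\,c^T(\mathcal B).$$
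The last step is localization in equivariant Chow theory [EG]. The equivariant integral is a polynomial in $z$ and $t$.

The series $H_N(\tau)$ is a Laurent polynomial divided by $\prod(1-\tau_x/\tau_y)$, the product running over the inversions. By (4), after the substitution it is regular at $z=0$, and its value there is the ordinary Hilbert series. Also $\kappa=1$ at $z=0$. Hence
$$h(t)=(-t)^\nu\int_Zc_t(\mathcal A)\,c(\mathcal B).$$
Since $h(0)=1$, we must have $\nu=0$. This is the formula of Theorem B, and Lemma 1(a) gives log-concavity. ∎

*Example.* For the $2\times2$ determinant, $v=3412$ and $(m_1,\dots,m_4)=(1,1,2,1)$. Here $Z=\mathbb P^1$ parametrizes the line $S^3_1=S^2_1\subset V_C$. Both $\mathcal A$ and $\mathcal B$ are $\mathcal O(1)$ plus a trivial bundle, so $h(t)=1+t$.

## 4. Proof of Theorem A

The link between ladders and Schubert varieties is known. For two-sided mixed ladders it is due to Escobar, Fink, Rajchgot and Woo; see [Rob]. We prove the version we need. Field extension does not change Hilbert series, so we take $\Bbbk$ algebraically closed.

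A ladder $Y$ is a skew shape. It is the region between an upper and a lower lattice path, which do not cross and which run from the southwest corner of the matrix to its northeast corner. A *boundary rectangle* is a rectangle of entries with its northwest corner on the upper path and its southeast corner on the lower path. It is contained in $Y$.

**Proposition 3.** *Impose arbitrary upper bounds on the ranks of the boundary rectangles. Every irreducible component of the resulting closed subset of $\Bbbk^Y$ is a Kazhdan–Lusztig variety at a 321-avoiding permutation.*

*Proof.* Let $R$ be the set of rows and $C$ the set of columns. Each path has one step for each element of $C\sqcup R$, so it orders this set. Let $<$ be the order from the lower path, and $\prec$ the order from the upper path.

The two orders agree on $R$ and on $C$. The entry in row $y$ and column $x$ lies above a path exactly when $x$ precedes $y$ on that path. So the inversions are exactly the pairs $(x,y)\in C\times R$ whose entry lies in $Y$. Thus (4) holds and the permutation avoids 321. Moreover, $U''$ consists of the maps $1+\xi$ with $\xi:V_C\to V_R$ supported on $Y$.

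Let $\square_{ij}$ be the submatrix whose columns $x$ satisfy $e_x\in F_i\cap G_j$ and whose rows $y$ satisfy $e_y\notin F_i+G_j$. The nonempty $\square_{ij}$ are precisely the boundary rectangles.

Take $a\in G_j\cap V_R$ and $b\in G_j\cap V_C$. Then $(1+\xi)(a+b)$ lies in $F_i$ if and only if $b\in F_i$ and $a+\xi b\in F_i$. Consequently,
$$\dim\big(F_i\cap(1+\xi)G_j\big)=\dim(F_i\cap G_j)-\operatorname{rank}\xi[\square_{ij}].$$
So the rank bounds define the intersection of $U''G$ with a closed $B$-stable set of flags. Such a set is a finite union of Schubert varieties. Each of them meets $U''G$ in the empty set or in a Kazhdan–Lusztig variety, which is irreducible. ∎

When $Y$ is the full matrix, every southwest-justified submatrix is a boundary rectangle. This gives all matrix Schubert varieties.

*Proof of Theorem A.* The ideal $I_M(Y)$ is prime by Herzog and Trung [HT, §§2, 4]. Indeed, the generators of the prime ideal $I_M(\mathbf X)$ form a Gröbner basis for a diagonal term order. A minor whose main diagonal lies in $Y$ is contained in $Y$. The division algorithm therefore gives $I_M(Y)=I_M(\mathbf X)\cap\Bbbk[Y]$.

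Consider a generating $k\times k$ minor in the last $\rho_k-1$ rows. Its bounding rectangle lies in $Y$. Extend this rectangle to the left and right until its northwest and southeast corners reach the two paths. The rows do not change, so all $k\times k$ minors of the resulting boundary rectangle lie in $I_M(Y)$. For a minor in the last $\gamma_k-1$ columns, extend up and down instead.

Hence the zero set of $I_M(Y)$ is defined by rank bounds on boundary rectangles. Since $I_M(Y)$ is prime, Proposition 3 identifies $R_M(Y)$, as a graded ring, with the coordinate ring of a variety covered by Theorem B. ∎

## 5. A formula for acyclic digraphs

Let $\Gamma$ be an acyclic digraph without multiple edges. Suppose it has a unique source $o$ and a unique sink $\infty$. Write $E$ for its edge set and $I$ for the set of remaining vertices.

We build a tower $X_\Gamma$ of projective bundles. Start from a point, with $L_o=\mathcal O$. For each $v\in I$, in an order compatible with the edges, pass to the bundle of rank-one quotients of $\bigoplus_{u\to v}L_u$. Call the universal quotient $L_v$. By induction each $L_v$ is globally generated, so $x_v=c_1(L_v)$ is nef. Note that $x_o=0$.

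Let $\mathcal G$ be a set of pairs $g=(g^-,g^+)$ of distinct vertices, each joined by a directed path from $g^-$ to $g^+$. For $v\in I$, put
$$a_v=\operatorname{indeg}(v)-1-\#\{g:g^+=v\},\qquad b_v=\operatorname{outdeg}(v)-1-\#\{g:g^-=v\}.$$
Consider the series
$$\frac{\prod_{g\in\mathcal G}(1-y_{g^-}/y_{g^+})}{\prod_{u\to v}(1-y_u/y_v)},\tag{7}$$
expanded in powers of the $y_u/y_v$. Set $y_o=1$ and $y_\infty=1/t$, and let $H(t)$ be the constant term in the variables $y_v$, $v\in I$. Constant terms of this kind are standard in the study of flow polytopes [BV].

**Proposition 4.** *If all $a_v\ge0$, then*
$$(1-t)^{|E|-|I|-|\mathcal G|}H(t)=\int_{X_\Gamma}\ \prod_{\substack{g\in\mathcal G\\g^+\ne\infty}}(x_{g^+}-x_{g^-})\ \prod_{v\in I}(1+x_v)^{a_v}(1+tx_v)^{b_v}.$$

*Proof.* For $v\in I$ with in-neighbours $u_1,\dots,u_e$, define operators
$$\pi_vf=\sum_i\frac{f|_{y_v=y_{u_i}}}{\prod_{j\ne i}(1-y_{u_j}/y_{u_i})},\qquad
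\partial_vf=\sum_i\frac{f|_{x_v=x_{u_i}}}{\prod_{j\ne i}(x_{u_i}-x_{u_j})}.$$
The operator $\partial_v$ is the pushforward formula for the step $v$ of the tower.

For $k>-e$, the expression $\pi_v(y_v^k)$ is the complete homogeneous polynomial of degree $k$ in the $y_{u_i}$, interpreted as zero when $k<0$. This is also the constant term in $y_v$ of $y_v^k/\prod_i(1-y_{u_i}/y_v)$.

Take constant terms one vertex at a time, from last to first. Negative powers of $y_v$ outside the incoming-edge factors come only from pairs with $g^+=v$. There are fewer than $e$ such pairs, because $a_v\ge0$. So $H(t)$ is obtained by applying the $\pi_v$, from last to first, to
$$f=\frac{\prod_g(1-y_{g^-}/y_{g^+})}{\prod_{u\to\infty}(1-ty_u)}$$
and then setting $y_o=1$.

These operators preserve the ring $\mathbb Q[t,y_v^{\pm1},(1-ty_v)^{-1}:v\ne\infty]$ and commute with expansion in $t$. Embed this ring in $\mathbb Q(t)[[x]]$ by $y_v=\mu(x_v)$. By (2),
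$$\pi_vf=(1-t)^{1-e}\,\partial_v\!\left(f\cdot\frac{(1+x_v)^{e-1}}{1+tx_v}\prod_{u\to v}(1+tx_u)\right).$$
The multiplier involves only $v$ and earlier vertices. It therefore commutes with the operators of later vertices, and all the multipliers can be moved inside.

Again by (2), the factors of $f$ become:

- $(1+tx_u)/(1-t)$ for an edge $u\to\infty$;
- $(1-t)/(1+tx_{g^-})$ for a pair with $g^+=\infty$;
- $(1-t)(x_{g^+}-x_{g^-})/\big((1+tx_{g^-})(1+x_{g^+})\big)$ for any other pair.

Multiplying everything together gives $(1-t)^{|I|+|\mathcal G|-|E|}$ times the stated integrand, up to a power of $1+tx_o$. Applying all the $\partial_v$ and setting $x_o=0$ is integration over $X_\Gamma$. ∎

*Proof of Theorem D.* Subdividing edges does not change the flow polytope, so we may assume there are no multiple edges. Take $\mathcal G=\varnothing$. Then $H(t)$ is the Ehrhart series of the unit flow polytope, which has dimension $|E|-|I|-1$. Hence
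$$h^*(t)=\int_{X_\Gamma}\prod_{v\in I}(1+x_v)^{\operatorname{indeg}(v)-1}(1+tx_v)^{\operatorname{outdeg}(v)-1},$$
and Lemma 1(b) applies. ∎

## 6. Proof of Theorem C

Order polytopes of strongly planar posets are flow polytopes [MMS]. To reach all posets of dimension two, we start from a grid and remove each unwanted element by imposing one binomial relation.

Let $\Gamma$ be the grid with vertex set $\{0,\dots,m\}^2$ and edges directed east and north. Thus $o=(0,0)$ and $\infty=(m,m)$. Order its $m^2$ square cells by declaring $g\preceq g'$ if $g'$ is weakly south and weakly east of $g$.

For $m$ large, $P$ is isomorphic to an induced subposet of the cells that omits the northeast cell. Fix such an embedding, and let $\mathcal G$ be the set of cells not in $P$. For a cell $g$, let $g^-$ and $g^+$ be its southwest and northeast corners.

Take a variable $c_e$ over $\mathbb C$ for each edge $e$. If $g$ has west, north, south and east sides $\mathsf w,\mathsf n,\mathsf s,\mathsf e$, put
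$$r_g=c_{\mathsf w}c_{\mathsf n}-c_{\mathsf s}c_{\mathsf e},\qquad \partial g=\mathsf w+\mathsf n-\mathsf s-\mathsf e\in\mathbb Z^E.$$
The vectors $\partial g$ form a basis of the cycle lattice, which is a direct summand of $\mathbb Z^E$.

**Lemma 5.** *For any set $\mathcal G'$ of cells, the $r_g$ with $g\in\mathcal G'$ form a regular sequence and generate a prime ideal containing no variable.*

*Proof.* Stratify the zero locus by the set $S$ of vanishing coordinates. For $S=\varnothing$, the equations define a reduced connected subtorus of codimension $|\mathcal G'|$, because the $\partial g$ are part of a basis of $\mathbb Z^E$.

Now consider a nonempty stratum with $S\ne\varnothing$. Say that a cell of $\mathcal G'$ is *touched* if it has a side in $S$, and let $q$ be the number of touched cells. By its equation, a touched cell has a south or east side in $S$, and also a west or north side in $S$.

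Assign to each touched cell one of its south or east sides in $S$. This assignment is injective. It misses any edge of $S$ whose midpoint $(i,j)$ maximizes $j-i$. Hence $|S|>q$.

The untouched cells impose independent character equations on $(\mathbb C^*)^{E\setminus S}$. So the stratum has codimension at least $|S|+|\mathcal G'|-q>|\mathcal G'|$ in $\mathbb C^E$.

Every component of the zero locus has codimension at most $|\mathcal G'|$. Hence the only component is the closure of the subtorus. The zero scheme is thus an irreducible, generically reduced complete intersection, and so it is integral. ∎

**Lemma 6.** *For this $\Gamma$ and $\mathcal G$, we have $H(t)=\sum_{k\ge0}\Omega_P(k+1)\,t^k$.*

*Proof.* Give $c_{u\to v}$ the multidegree $y_u/y_v$. By Lemma 5 and the Koszul complex, (7) is the Hilbert series of $A=\mathbb C[c_e]/(r_g:g\in\mathcal G)$. The coefficient of $t^k$ in $H(t)$ is the dimension of the span in $A$ of the monomials $c^\varphi$, where $\varphi$ runs over the nonnegative integer flows of strength $k$ from $o$ to $\infty$.

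By Lemma 5, $A$ embeds in its localization $\mathbb C[\mathbb Z^E/\Lambda]$, where $\Lambda$ is spanned by the $\partial g$ with $g\in\mathcal G$. So this dimension is the number of such flows modulo $\Lambda$.

Let $\varphi_0$ be the path along the south and east sides of the grid. Every integer flow of strength $k$ can be written uniquely as
$$k\varphi_0+\sum_g\eta(g)\,\partial g,\qquad \eta(g)\in\mathbb Z,$$
with the sum over all cells. Reading off the value on each edge shows that the flow is nonnegative exactly when $\eta$ is order-preserving with values in $\{0,\dots,k\}$.

Two flows are congruent modulo $\Lambda$ exactly when their functions $\eta$ agree on $P$. Finally, every order-preserving map $\eta:P\to\{0,\dots,k\}$ extends to all cells, by $g\mapsto\max(\{0\}\cup\{\eta(p):p\in P,\ p\preceq g\})$. ∎

We now apply Proposition 4. Each $v\in I$ is the northeast corner of exactly $\operatorname{indeg}(v)-1$ cells and the southwest corner of exactly $\operatorname{outdeg}(v)-1$ cells. So
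$$a_v=\#\{p\in P:p^+=v\},\qquad b_v=\#\{p\in P:p^-=v\}.$$
Moreover, $|E|-|I|-|\mathcal G|=(m^2+1)-(m^2-n)=n+1$.

Let $\mathcal G'$ be $\mathcal G$ without the northeast cell. By (1), Lemma 6 and Proposition 4,
$$W_P(t)=\int_{X_\Gamma}\prod_{g\in\mathcal G'}(x_{g^+}-x_{g^-})\prod_{p\in P}(1+x_{p^+})(1+tx_{p^-}).\tag{8}$$

It remains to show that the first product is the class of an integral subvariety. Let $\mathcal U$ be the set of tuples $(c_e)$, indexed by the edges not ending at $\infty$, such that every $v\in I$ has a nonzero incoming coordinate. By construction, $\mathcal U\to X_\Gamma$ is a principal $(\mathbb C^*)^I$-bundle, and $c_{u\to v}$ is the section of $L_v\otimes L_u^{-1}$ given by the universal quotient map.

For $g\in\mathcal G'$, the binomial $r_g$ involves no edge ending at $\infty$. It is a section of $L_{g^+}\otimes L_{g^-}^{-1}$. Let $Z_P$ be the common zero scheme of these sections.

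The preimage of $Z_P$ in $\mathcal U$ contains $(1,\dots,1)$. By Lemma 5 it is integral of codimension $|\mathcal G'|$. So $Z_P$ is integral, its class is $\prod_{g\in\mathcal G'}(x_{g^+}-x_{g^-})$, and
$$\dim Z_P=(m^2-1)-(m^2-n-1)=n.$$
Thus (8) becomes
$$W_P(t)=\int_{Z_P}\ \prod_{p\in P}(1+x_{p^+})(1+tx_{p^-}).$$
All the classes $x_v$ are nef, so Lemma 1(b) proves Theorem C. ∎
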